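# Monodromy and vanishing cycles of curves on arbitrary projective surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a topological description of the vanishing cycles and the monodromy group of every sufficiently ample linear system on every smooth complex projective surface $X$. Such a description was known only for simply connected $X$. When $\pi_1X$ is virtually polycyclic we obtain a closed formula: the monodromy group is cut out by the adjunction formula and one spin bordism invariant. As a consequence, the monodromy of a high power of an ample line bundle has finite index in the mapping class group if and only if $\pi_1X$ is finite.

## 1. Introduction

Let $X$ be a smooth connected complex projective surface, $L$ a very ample line bundle, and $C\in|L|$ a smooth curve of genus $g$. The family of smooth curves in $|L|$ has a monodromy group $\Gamma\le\operatorname{Mod}(C)$. A simple closed curve on $C$ is a *vanishing cycle* if it is contracted to the node in a degeneration of $C$ to a one-nodal member of $|L|$. Donaldson [D] asked which curves are vanishing cycles.

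### Previous results

For toric surfaces the problem was solved by Crétois–Lang [CL1, CL2], Salter [S] and Calderon–Salter [CS1]. Banerjee and Salter treated complete intersections [BS1]. They then proved the strongest result so far [BS2]: if $\pi_1X=1$ and $L$ is the product of a 6-jet ample and a very ample line bundle, then $\Gamma$ is the stabilizer of an $r$-spin structure.

Much less was known when $\pi_1X\ne1$. Banerjee [B1] asked when $\Gamma$ has finite index for high powers of an ample bundle. He showed that it does not if $b_1(X)>0$ or if $\pi_1X$ is infinite and torsion-free. He also studied $\Gamma$ modulo the Johnson filtration [B1] and its action on character varieties [B2]. These results do not determine $\Gamma$ or the vanishing cycles.

### New results

Throughout, $L$ is **6-jet ample**. This means that $H^0(L)\to\bigoplus_i L/\mathfrak m_{x_i}^{k_i}L$ is onto whenever the points $x_i$ are distinct and $\sum k_i\le7$. Any product of six very ample bundles has this property.

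Let $N=(K_X\otimes L)^{-1}$. Adjunction gives a bundle map $\Phi:TC\to N$ covering $C\hookrightarrow X$. A superscript $\times$ denotes the complement of the zero section. Put
$$G=\pi_1X,\qquad \widehat G=\pi_1(N^\times).$$
Then $\widehat G$ is a central extension of $G$ by the cyclic group generated by the fibre class $z$. This group is $\mathbb Z/r$, where $r\ge0$ generates the image of $c_1(N):\pi_2X\to\mathbb Z$. By the Lefschetz hyperplane theorem, $\Phi$ induces surjections
$$\rho:\pi_1C\to G,\qquad \varphi:\pi_1(T^\times C)\to\widehat G .$$

We use three definitions for simple closed curves on $C$.

* A curve is **admissible** if it is nonseparating and its lift by tangent vectors lies in $\ker\varphi$.
* A curve $c$ is **unobstructed** if it is admissible and $\pi_1(C\setminus c)\to G$ is onto.
* Two curves are **dual** if they meet transversally in one point.

Let $\mathcal A$ be the graph of isotopy classes of admissible curves, with edges joining dual curves.

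**Theorem A.** *Let $X$ be any smooth projective surface and $L$ a 6-jet ample line bundle.*

1. *The vanishing cycles are exactly the vertices of one connected component of $\mathcal A$. They are all unobstructed.*
2. *There is a genus 6 subsurface $W\subset C$, the Milnor fibre of an ordinary quintuple point, with the following property. Every unobstructed curve that is disjoint from some one-holed torus in $W$ is a vanishing cycle, and the Dehn twists about these curves generate $\Gamma$.*

Thus $\varphi$ and any one vanishing cycle determine all the vanishing cycles and the group $\Gamma$.

The closed formula needs one more invariant. Attach cells of dimension at least 3 to $X$ to kill the kernel of $c_1(N)$ on $\pi_2$ and all higher homotopy groups. Call the result $Y$. The bundle $N$ extends to a bundle $\theta$ on $Y$, and $\theta^\times$ is a $K(\widehat G,1)$. Let $\Omega$ be the bordism group of closed oriented 3-manifolds $M$ with a map $\psi:M\to Y$ and a spin structure on $TM-\psi^*\theta$.

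Let $\Sigma$ be $C$ minus an open disc, with a base vector on $\partial\Sigma$. Put
$$\mathcal M=\{f\in\operatorname{Mod}(\Sigma):\ \varphi f_*=\varphi\text{ on }\pi_1(T^\times\Sigma)\}.$$
The image of $\mathcal M$ in $\operatorname{Mod}(C)$ is the stabilizer $\operatorname{Mod}(C)[\varphi]$ of the conjugacy class of $\varphi$, since pushing the disc realizes every conjugation.

For $f\in\mathcal M$, the bundle maps $\Phi,\ \Phi\circ df:T\Sigma\to\theta$ are homotopic rel boundary. The homotopy is unique up to homotopy because $\theta^\times$ is aspherical. So the vertical tangent bundle of the mapping torus $M_f$ of $f:C\to C$ has a bundle map to $\theta$, and $TM_f-\psi^*\theta$ is trivialized by the circle direction. Define
$$\beta(f)=[M_f]-[M_{\mathrm{id}}]\in\Omega .$$

**Theorem B.** *Suppose that $G$ is virtually polycyclic. There is a constant $g_0$, depending only on the group $G$, such that the following hold if $g\ge g_0$.*

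1. *A simple closed curve is a vanishing cycle if and only if it is unobstructed.*
2. *The map $\beta:\mathcal M\to\Omega$ is a surjective homomorphism, and $\Gamma$ is the image of $\ker\beta$ in $\operatorname{Mod}(C)$. Hence*
$$\operatorname{Mod}(C)[\varphi]/\Gamma\ \cong\ \Omega\big/\beta\big(\ker(\mathcal M\to\operatorname{Mod}(C))\big).$$

**Theorem C.** *If $G$ is infinite, then $\Gamma$ has infinite index in $\operatorname{Mod}(C)$. If $G$ is finite and $g\ge g_0$, then $\Gamma$ has finite index.*

Theorem C answers [B1, Question 1] for every surface. Theorem B covers all surfaces with finite or abelian fundamental group, and all surfaces of Kodaira dimension zero. For groups that are not virtually polycyclic, Theorem A applies, but we do not know whether every unobstructed curve is a vanishing cycle.

### Method

As in [BS2], we start with the Milnor fibre of a singularity. The new step is the following. If the curves carry a marked point, the monodromy contains many point-pushing maps for formal reasons. We let the marked point approach a singular point, and then trade it for one foot of a handle in the Milnor fibre. This shows that $\Gamma$ can push that foot along every loop that is trivial in $\widehat G$. Push subgroups of this kind appear in [S, CS2] as a tool for generating spin and framed mapping class groups. Here we obtain them directly from the geometry.

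## 2. Preliminaries

Mapping classes of a surface with boundary fix the boundary pointwise. For a framing $\xi$ of such a surface $R$, let $\operatorname{Mod}(R)[\xi]$ be the group preserving $\xi$ up to homotopy rel boundary. It depends only on the free homotopy class of $\xi$. A *handle* is a one-holed torus.

We use the following known results, and one more that is stated in §6.

**(Q1)** [V, Chapters 2–3] The fundamental group of a hypersurface complement in affine or projective space is generated by loops in a general line through the base point. The group $\Gamma$ is generated by the twists about the vanishing cycles of a general pencil. All vanishing cycles form one $\Gamma$-orbit.

**(Q2)** [N, Lemma 1.5] Let $E\to B$ be a smooth surjective morphism of smooth connected varieties with connected fibres. For a general fibre $F$, the sequence $\pi_1F\to\pi_1E\to\pi_1B\to1$ is exact.

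**(Q3)** [PS, Theorems A and B] Let $W$ be the Milnor fibre of an isolated plane curve singularity, of genus at least 5 and not of type $A_n$ or $D_n$. Let $\xi$ be its framing by the Hamiltonian vector field. The monodromy group of a versal deformation is $\operatorname{Mod}(W)[\xi]$. Every nonseparating curve in $W$ of winding number 0 is a vanishing cycle of this deformation.

**(Q4)** [CS2] If a framed surface $(R,\xi)$ has connected boundary and genus at least 5, then $\operatorname{Mod}(R)[\xi]$ is generated by twists about nonseparating curves of winding number 0.

**(Q5)** [P, Theorem D] In a compact connected surface of genus $n\ge h$, the complex of disjoint parametrized genus $h$ subsurfaces with connected boundary is $\frac{n-2h-1}{h+1}$-connected. The same holds for subsurfaces *tethered* by an arc to $I$, where $I$ is a finite disjoint union of open intervals in the boundary.

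### Winding numbers

Call a curve or a connected subsurface of $C$ **null** if its fundamental group maps trivially to $G$. For an oriented null curve $c$ with tangent lift $\vec c$, define $w(c)\in\mathbb Z/r$ by $\varphi(\vec c)=z^{w(c)}$.

Let $R$ be a null subsurface with nonempty boundary. The map $\varphi:\pi_1(T^\times R)\to\mathbb Z/r$ lifts to a $\mathbb Z$-valued homomorphism sending the fibre to 1. So $R$ has a framing whose winding numbers reduce to $w$. We call such a framing **compatible**.

A mapping class supported in $R$ preserves $\ker\rho$. If it preserves a compatible framing, then it also preserves $\varphi$. Indeed, over $R$ the map to $K(G,1)$ is null-homotopic, and the map from $T^\times R$ to $K(\widehat G,1)$ factors up to homotopy through the framing.

We recall two properties of winding numbers [HJ]. The winding numbers of the oriented boundary curves of a pair of pants sum to $-1$. If $c$ and $e$ are dual null curves, then
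$$\text{the curve }T_e^{\pm k}(c)\text{ of class }[c]+k[e]\text{ has winding number }w(c)+k\,w(e).\tag{1}$$

The admissible curves are the nonseparating null curves with $w=0$. A **unit curve** is an oriented nonseparating null curve with $w=1$. By (1), a null curve dual to a unit curve $e$ can be given any winding number by twisting about $e$. A **block** is a null subsurface of genus 2 with connected boundary.

**Lemma 1.** *Every null handle contains an admissible curve. If $c$ is an admissible curve in a block $P$, there is a unit curve $e\subset P\setminus c$ with $P\setminus(c\cup e)$ connected. Every block contains a dual pair of unit curves.*

*Proof.* For the first claim, run the Euclidean algorithm using (1) for a compatible framing. For the second, put $c$ in a handle in $P$ and choose an admissible curve $c'$ in a disjoint handle in $P$. Let $e$ be a band sum of $c$ and $c'$, suitably oriented. For the third, twist a curve dual to $e$ about $e$. ∎

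The same proof applies to the integer winding numbers of any framing.

### Pushing a foot

Let $e$ be an oriented nonseparating null curve. Cut $C$ along $e$, and let $e_+$ be the boundary circle coming from the right side of $e$. Cap $e_+$ with a disc and call the resulting surface $C_e$. Pushing the cap [FM, §4.2] defines
$$\operatorname{Push}_e:\pi_1(T^\times C_e)\to\operatorname{Mod}(C).$$
The map to $X$ extends over the cap. If $e$ is a unit curve, it has the winding number of the boundary of a disc, so $\Phi$ also extends over the cap. In that case put
$$\widehat K_e=\ker\big(\pi_1(T^\times C_e)\to\widehat G\big).$$

**Lemma 2.**

1. *Let $E$ be a connected subsurface of the cut surface having $e_+$ as a boundary component. Consider two embedded arcs in $E$ with the same ends, running from another boundary component to $e_+$. They differ by a push along a loop in $E\cup\mathrm{cap}$.*
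2. *The map $\operatorname{Push}_e(\gamma)$ does not change the homotopy class in $X$ of a loop that avoids $e$. It changes the class of an arc ending on $e_+$ by appending $\gamma$. If $e$ is a unit curve, the same holds for paths of tangent vectors and their classes in $N^\times$.*

*Proof.* For (1), drag the cap back along the first arc and then out along the second. For (2), on $C_e$ the push is isotopic to the identity through an isotopy that moves the cap along $\gamma$. ∎

It follows that a nonseparating null curve $e$ has a null dual if and only if $\pi_1(C\setminus e)\to G$ is onto. If this map is onto, a push makes any dual curve null. Conversely, removing a null subsurface with connected boundary does not change the image in $G$.

## 3. The push theorem

All our statements are invariant under parallel transport among the smooth members of $|L|$, so we may choose $C$. Since adjunction holds in families, $\Gamma\le\operatorname{Mod}(C)[\varphi]$.

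**Proposition 3.** *For a suitable $C$ there are null subsurfaces $P_0\subset W_1\subset W$, a compatible framing $\xi$ of $W$, and a nonseparating curve $a\subset P_0$ of $\xi$-winding number 1 with the properties below. Here $P_0$ is a block, $W_1$ has genus 3 and connected boundary, and $W$ is the Milnor fibre of an ordinary quintuple point.*

* **(a)** *The group $\operatorname{Mod}(W)[\xi]$ maps into $\Gamma$. Every curve that is nonseparating in $W$ and has $\xi$-winding number 0 is a vanishing cycle.*
* **(b)** *The group $\Gamma$ is generated by twists about vanishing cycles, each contained in $W$ or disjoint from $W_1$.*
* **(c)** $\operatorname{Push}_a(\widehat K_a)\subset\Gamma$.

*Proof.* **Step 1: two singularities.** Fix $p\in X$ and local coordinates $(u,y)$ at $p$, with maximal ideal $\mathfrak m$. Trivialize $L$ near $p$ by a global section $\sigma_0$. Write $C_s$ for the zero locus of a section $s$. Put
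$$V=\{s\in H^0(L):s\equiv u^3+y^4 \bmod\mathfrak m^5\},\qquad V_\infty=H^0(L\otimes\mathfrak m^5).$$
Every $s$ in the affine space $V$ has an $E_6$ singularity at $p$. Let $V^\circ\subset V$ consist of those $s$ for which $C_s$ is smooth away from $p$. It is Zariski open because the Milnor number at $p$ is constant on $V$.

For $x\ne p$ let $V_x=\{s\in V:s(x)=0\}$. By 6-jet ampleness, $V_x$ is a hyperplane whose only base points are $p$ and $x$. The sections singular at $x$ have codimension 2 in it. By Bertini's theorem, $V_x\cap V^\circ\neq\emptyset$.

Choose $s_0\in V^\circ$. Choose $s_\infty\in V_\infty$ whose quintic term is a product of five distinct linear forms, one of them $u$, and whose curve is smooth away from $p$. This is again possible by jet ampleness and Bertini's theorem.

Let $B_2$ be a Milnor ball for $s_\infty$. Let $\mathcal U\subset H^0(L)$ be a small open ball about $s_\infty$, so that for $s\in\mathcal U$ the curve $C_s$ is transverse to $\partial B_2$ and smooth outside $B_2$. The Jacobian ideal of $s_\infty$ contains $\mathfrak m^7$, so $\mathcal U$ is a versal deformation. Choose $\tau>0$ with
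$$s_\infty+t^{-1}s_0\in\mathcal U\quad\text{for }\tau\le|t|\le\infty.\tag{2}$$
Choose a compact convex set $Z\subset V$ with
$$s_0+ts_\infty\in\operatorname{int}Z\quad\text{for }|t|\le\tau.\tag{3}$$
The family $V$ is equisingular at $p$. So there is a ball $B_1\subset\operatorname{int}B_2$ about $p$ such that, for all $s\in Z$:

* $p$ is the only critical point of $s$ in $B_1$;
* $C_s$ is transverse to $\partial B_1$;
* $C_s\cap B_1$ is a topological disc.

**Step 2: a base point near $p$.** Choose $\sigma\in V_\infty$ with $\sigma\equiv y^5\bmod\mathfrak m^6$. On $C_{s_0}$ we have $|u|\sim|y|^{4/3}$ near $p$. Since $u$ divides the quintic term of $s_\infty$,
$$s_\infty(x)/\sigma(x)\to0\quad\text{as }x\to p\text{ along }C_{s_0}.$$
Take $x\in C_{s_0}\cap\operatorname{int}B_1$ very close to $p$, and replace $s_\infty$ by $s_\infty-\frac{s_\infty(x)}{\sigma(x)}\sigma$. Now $s_0$ and $s_\infty$ both vanish at $x$, and the open conditions (2) and (3) still hold.

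The triples $(x,s_0,s_\infty)\in(X\setminus p)\times V\times V_\infty$ with $s_0(x)=s_\infty(x)=0$ form an irreducible variety. After a further small perturbation, $x$ is therefore a general point of $X$ and
$$\ell=\{s_t=s_0+ts_\infty:\ t\in\mathbb C\}$$
is a general line in $V_x$. The sets $\mathcal U,Z,B_1,B_2$ are unchanged. All the curves $C_{s_t}$ are smooth at $x$. Put $\ell^\circ=\ell\cap V^\circ$. Adjust $\tau$ slightly so that the circle $|t|=\tau$ lies in $\ell^\circ$, and use $t=\tau$ as base point.

Let $C=C_{s_\tau+\eta\sigma_0}$, with $\eta\neq0$ small enough for the finitely many perturbations below. Put $W=C\cap B_2$ and $W_1=C\cap B_1$. These are the Milnor fibres of the quintuple point and of $E_6$. They have genus 6 and 3, and $\partial W_1$ is connected.

For any section, its Hamiltonian vector field on $B_2$ corresponds under adjunction to one fixed nowhere zero section $\nu$ of $N|_{B_2}$. So the Hamiltonian framing $\xi$ of $W$ is compatible, and (Q3) gives (a). Choose $a\subset P_0\subset W_1$ by Lemma 1.

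For (b), consider the pencil $s_\tau+\eta\sigma_0+(t-\tau)s'$, where $s'\in H^0(L)$ is general and close to $s_\infty$. Choose its vanishing paths inside the two discs $|t|\le\tau$ and $|t|\ge\tau$. Over the first disc all curves are transverse to $\partial B_1$, so the vanishing cycles miss $\partial W_1$. Over the second disc all curves come from $\mathcal U$, so the vanishing cycles lie in $W$. Now (Q1) gives (b).

**Step 3: pushing the marked point.** Let $B_0\subset B_1$ be a very small ball about $p$, not containing $x$. Put $S=C_{s_\tau}\setminus\operatorname{int}B_0$, and let $D\subset S\cap B_1$ be a small disc about $x$. Consider
$$\mathcal T=\{(s,n):\ s\in V^\circ,\ n\in N^\times|_{C_s\setminus p}\}.$$
By adjunction, a point of $\mathcal T$ is a curve with a nonzero tangent vector. The bundle of links at $p$ extends over the contractible space $V$, so it has a preferred trivialization. We obtain a monodromy homomorphism
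$$\mu:\pi_1\mathcal T\to\operatorname{Mod}(S\setminus\operatorname{int}D).$$
On the fundamental group $\pi_1(T^\times S)$ of the fibre over $s_\tau$, it is disc-pushing.

The other projection $\mathcal T\to N^\times|_{X\setminus p}$ is smooth and surjective, with connected fibres $V_{x'}\cap V^\circ$. Its target has fundamental group $\widehat G$. Embed $\ell^\circ$ in $\mathcal T$ by $t\mapsto(s_t,\nu(x))$. By (Q2) and (Q1), $\pi_1\ell^\circ$ maps onto $\ker(\pi_1\mathcal T\to\widehat G)$. Hence
$$\operatorname{Push}(\gamma)\in\mu(\pi_1\ell^\circ)\quad\text{for all }\gamma\in\ker\big(\pi_1(T^\times S)\to\widehat G\big).\tag{4}$$

**Step 4: trading the marked point for a foot.** Identify $S$ with $C\setminus\operatorname{int}B_0$. Join $\partial W_1$ to the right side of $a$ by a band in $W_1$. In $C_a$, the union of $C\setminus W_1$, a collar of $\partial W_1$, this band and the cap is diffeomorphic to $S$. So there is an embedding
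$$\iota:S\to C_a$$
which is the identity outside $B_1$ and sends $D$ to the cap.

The framing $\xi$ extends over the cap because $a$ has winding number 1. The surface $S\cap B_1$ is an annulus, and $\iota$ is the identity on one of its boundary circles. Therefore $\iota^*\xi\simeq\xi$ on $S\cap B_2$, and $\Phi\circ d\iota\simeq\Phi$ on $S$. The embedding induces
$$\iota_*:\operatorname{Mod}(S\setminus\operatorname{int}D)\to\operatorname{Mod}(C),\qquad \iota_*\operatorname{Push}(\gamma)=\operatorname{Push}_a(\iota_*\gamma).$$

We claim that $\iota_*\mu(\pi_1\ell^\circ)\subset\Gamma$. Let $\Delta_1=\{|t|\le\tau\}$. Let $\Delta_2\subset\mathbb C$ be a closed topological disc that meets $\Delta_1$ only at $\tau$ and has the remaining points of $\ell\setminus\ell^\circ$ in its interior. The group $\pi_1\ell^\circ$ is generated by finitely many loops, each lying in $\Delta_1$ or in $\Delta_2$.

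*A loop in $\Delta_1$.* The family of marked discs $(C_{s_t}\cap B_1,\,p,\,x,\,\nu(x))$ extends over all of $\Delta_1$, so it is trivial. The monodromy $f$ is therefore supported outside $B_1$, and $\iota_*f$ is $f$ extended by the identity on $W_1$.

The curves $C_{s_t+\eta\sigma_0}$ are smooth along the loop. Their parts inside $B_1$ are smooth for all $t\in\Delta_1$, so these parts form a trivial bundle. Thus $\iota_*f$ is the monodromy of this loop of smooth curves, and $\iota_*f\in\Gamma$.

*A loop in $\Delta_2$.* The parts of $C_{s_t}$ outside $B_2$, inside $B_0$, and near $x$ form trivial bundles over all of $\Delta_2$. For the first part this follows from (2). For the other two it holds because $B_0$ and $D$ are small. So the monodromy $f$ is supported in $A=(S\cap B_2)\setminus\operatorname{int}D$.

Along the loop, the Hamiltonian vector fields frame the corresponding surfaces $A_t$. On $\partial A_t$ these framings are defined for all $t\in\Delta_2$. Hence
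$$f\in\operatorname{Mod}(A)[\xi]=\operatorname{Mod}(A)[\iota^*\xi].$$
It follows that $\iota_*f$ comes from $\operatorname{Mod}(W)[\xi]$, and it lies in $\Gamma$ by (a).

This proves the claim. Together with (4), it gives
$$\operatorname{Push}_a(\gamma)\in\Gamma\quad\text{for all }\gamma\in\widehat K_a\cap\pi_1(T^\times\iota S).\tag{5}$$

**Step 5: all loops.** Let $K_a=\ker(\pi_1C_a\to G)$. The projection $\widehat K_a\to K_a$ is onto. Its kernel consists of powers of the fibre class, and so is covered by (5). Let $\Pi\le K_a$ be the subgroup of loops whose lifts to $\widehat K_a$ push into $\Gamma$. We must show that $\Pi=K_a$.

By (5), $\Pi\supset K_a\cap\pi_1(\iota S)$. Moreover, $\Pi$ is invariant under $T_c$ for every curve $c\subset W\setminus a$ of $\xi$-winding number 0. Indeed, such a twist lies in $\Gamma$, preserves $\widehat K_a$, and conjugates $\operatorname{Push}_a(\gamma)$ to $\operatorname{Push}_a(T_c\gamma)$.

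The surface $\iota(S\cap B_2)$ is connected of genus 3. Choose in it a genus 2 subsurface $F_1$ that misses the cap and has two boundary components, one of them $\partial(\iota S)$. Put
$$F=F_1\cup\overline{C_a\setminus\iota S},\qquad E=\overline{\iota S\setminus F_1}.$$
Then $C_a=E\cup F$, and $E\cap F$ is a circle. Join this circle to the base point by a path in $E$. Since $F$ is null, $K_a$ is generated by $K_a\cap\pi_1E$ and the groups $k\,\pi_1(F)\,k^{-1}$ with $k\in\pi_1E$. The first of these lies in $\Pi$.

Fix $k\in\pi_1E$ and put $\Lambda=\{\lambda\in\pi_1F:k\lambda k^{-1}\in\Pi\}$. This subgroup contains $\pi_1F_1$. It is invariant under twists about curves in $F$ of $\xi$-winding number 0, since these twists fix $k$.

The surface $F$ is obtained from $F_1$ by attaching bands. Suppose that $\pi_1F'\subset\Lambda$ for an intermediate surface $F'$, and consider the next band. Choose a nonseparating curve $e\subset F_1$ of $\xi$-winding number 1. Close up the core of the band by an arc in $F'$ that crosses $e$ once. After twisting about $e$, the resulting curve $c$ has $\xi$-winding number 0.

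Since $F'\setminus c$ is connected, $e$ gives a based loop $\lambda$ in $F'$ that crosses $c$ exactly once. The element $T_c(\lambda)\lambda^{-1}\in\Lambda$ is $c^{\pm1}$, joined to the base point by a path in $F'$. Together with $\pi_1F'$, it generates the fundamental group of $F'\cup\text{band}$. By induction $\Lambda=\pi_1F$. This proves (c). ∎

## 4. Proof of Theorem A

Let $\mathcal X$ be the graph of isotopy classes of blocks in $C$, with edges joining disjoint blocks. By (Q5), all blocks in $W$ lie in one component $\mathcal X_0$. By Proposition 3(b), $\Gamma$ preserves $\mathcal X_0$. A mapping class supported in a block $P\in\mathcal X_0$ also preserves $\mathcal X_0$, since it acts on $\mathcal X$ and fixes $P$.

Call an oriented curve **good** if it lies in the orbit $\Gamma a$. Proposition 3(c) holds for every good curve, by conjugation. Fix a curve $b_0\subset P_0$ that is dual to $a$ and has $\xi$-winding number 0. It is a vanishing cycle by Proposition 3(a).

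**Lemma 4.** *In every block of $\mathcal X_0$, all unit curves are good and all admissible curves are vanishing cycles.*

*Proof.* Let $b$ be an admissible curve dual to $a$. By Lemma 2(1), $b=\operatorname{Push}_a(\gamma)b_0$ for some $\gamma$. Both curves are admissible, so $\gamma\in\widehat K_a$ by Lemma 2(2). Hence $b\in\Gamma b_0$. Translating by $\Gamma$, we obtain:

(i) *An admissible curve dual to a good curve is a vanishing cycle.*

Let $e$ be good and let $e'$ be a unit curve dual to $e$. In the handle they span, the curve $c$ of class $[e']-[e]$ is dual to $e$, and it is admissible by (1). So $T_c\in\Gamma$ by (i). Since $T_c^{\pm1}(e)=e'$ for one choice of sign, we obtain:

(ii) *A unit curve dual to a good curve is good.*

Now suppose that a block $P$ contains a good curve $e$. Let $P'$ be a disjoint block, and let $c\subset P'$ be a unit or admissible curve. Joining $P$ to $P'$ by a band gives a null subsurface. It contains a curve $d$ dual to both $e$ and $c$. After twisting about $e$, the curve $d$ is a unit curve, so it is good by (ii). By (i) and (ii), the lemma holds for $P'$.

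Every block contains a unit curve, and $\mathcal X_0$ has more than one vertex. So the lemma follows by induction along paths starting at $P_0$. ∎

Let $\mathcal N$ be the set of nonseparating curves that lie in some block of $\mathcal X_0$. Every vanishing cycle lies in $\Gamma b_0$. With Lemma 4 this shows:
$$\text{the vanishing cycles are exactly the admissible curves in }\mathcal N.\tag{6}$$
They have null duals, so they are unobstructed.

**Lemma 5.** *If $c\in\mathcal N$ and $b$ is a null curve dual to $c$, then $b\in\mathcal N$.*

*Proof.* We may move the pair $(c,b)$ by any mapping class preserving $\ker\rho$ and $\mathcal X_0$. Let $c\subset P\in\mathcal X_0$. A class supported in $P$ takes $c$ to a unit curve, which is good. An element of $\Gamma$ then takes it to $a$. Finally, a power of $T_a$ makes $b$ admissible. By (i), $b$ is now a vanishing cycle, so it lies in $\mathcal N$. ∎

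*Proof of Theorem A(1).* By (6) and Lemma 5, the vanishing cycles form a union of components of $\mathcal A$.

To see that there is only one component, let $c\subset P$ and $c'\subset P'$ be admissible curves in disjoint blocks. Choose a unit curve $e\subset P\setminus c$ as in Lemma 1. The union of $P$, $P'$ and a band contains a curve dual to each of $c$, $c'$ and $e$. Twisting it about $e$ makes it admissible. So $c$ and $c'$ have a common neighbour in $\mathcal A$. Since $\mathcal X_0$ is connected and every block contains an admissible curve, the claim follows from (6). ∎

*Proof of Theorem A(2).* Let $c$ be unobstructed and disjoint from a handle $H\subset W$. Then $C\setminus(H\cup c)$ is connected, and its fundamental group maps onto $G$. By Lemma 2, $c$ has a null dual disjoint from $H$. So some block contains both $c$ and $H$.

In this block, $c$ and a nonseparating curve $c'\subset H$ have a common dual. We have $c'\in\mathcal N$. Applying Lemma 5 twice gives $c\in\mathcal N$, so $c$ is a vanishing cycle.

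Each generator in Proposition 3(b) is the twist about an unobstructed curve disjoint from a handle in $W$. Hence these twists generate $\Gamma$. ∎

## 5. Proof of Theorem B(1)

In §§5–6, $G$ is virtually polycyclic. We take $g_0$ larger than the finitely many genus bounds that appear. All of them depend only on $G$.

**Lemma 6.** *For each $n$ there is a number $h(n)$ with the following property. Let $R$ have connected boundary and genus at least $h(n)$. Then every homomorphism $\pi_1R\to G$ is trivial on some genus $n$ subsurface with connected boundary.*

*Proof.* The property passes to group extensions: apply it first to the quotient and then to the kernel. So it suffices to treat cyclic groups and finite groups.

A homomorphism to a cyclic group factors through intersection with a nonseparating simple closed curve. So $h(n)=n+1$ works.

For a finite group of order $m$ we use a pigeonhole argument, as in [DT]. Take $m$ disjoint, jointly nonseparating curves and tether them disjointly to a point. This gives loops $a_1,\dots,a_m$ whose consecutive products $a_{i+1}\cdots a_j$ are represented by nonseparating simple curves. Two of the $m+1$ initial products have the same image. So one of these simple curves lies in the kernel, and a handle containing it has cyclic image.

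In large genus we can find $m+1$ disjoint such handles, tethered disjointly to one point. Two of them have the same image. They span a genus 2 subsurface with cyclic image, and this subsurface contains a handle with trivial image. Finally, find $n$ disjoint such handles and join them by bands. ∎

Put $h=h(2)$. Each block is disjoint from a genus $h$ subsurface with connected boundary. By (Q5), any two such subsurfaces are joined by a chain of them in which consecutive terms are disjoint. Each term contains a block. Hence $\mathcal X=\mathcal X_0$.

An unobstructed curve has a null dual, so it lies in a null handle. Joining this handle to a null handle in its complement gives a block. By (6), the curve is a vanishing cycle. This proves Theorem B(1). ∎

It follows that $\Gamma$ is normal in $\operatorname{Mod}(C)[\varphi]$, and that every unit curve in a null handle is good. We also obtain the following.

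**Lemma 7.** *If $R\subset C$ is null with connected boundary and $\xi$ is a compatible framing, then $\operatorname{Mod}(R)[\xi]$ maps into $\Gamma$.*

*Proof.* If $R$ has genus less than 5, enlarge it using Lemma 6 and extend $\xi$. By (Q4), the group is then generated by twists about admissible curves lying in blocks. These curves are vanishing cycles. ∎

## 6. Proof of Theorem B(2)

We first show that $\mathcal M$ is abelian modulo the preimage of $\Gamma$. We then compute $H_1(\mathcal M)$.

### 6.1 Marked handles

This subsection applies to any compact connected surface $E$ with a bundle map $TE\to\theta$. It also applies to framed surfaces, with $G=1$, $r=0$ and $h=2$.

Fix an open interval $I\subset\partial E$. A **marked handle** is an isotopy class of parametrized handle, tethered to $I$, whose two standard oriented curves are unit curves. Let $\mathcal K(E,I)$ be the complex of disjoint marked handles. The vertices of a simplex are ordered by the positions of their tethers in $I$. The next proof follows Putman's method [P].

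**Lemma 8.** *If $E$ has genus at least $3h+2$, then $\mathcal K(E,I)$ is connected and simply connected.*

*Proof.* Let $\mathcal S$ be the complex of tethered genus $h$ subsurfaces. It is simply connected by (Q5). Let $\mathcal Y$ be the complex with vertices of both kinds, whose simplices are the disjoint collections.

By Lemmas 6 and 1, each vertex of $\mathcal S$ contains a marked handle whose tether extends the given one. Choosing one for each vertex defines a simplicial retraction $\mathcal Y\to\mathcal K$. Every marked handle is adjacent to a vertex of $\mathcal S$. So $\mathcal Y$ is connected, and hence so is $\mathcal K$.

Let $(v_i)$ be an edge loop in $\mathcal K$. Choose $Q_i\in\mathcal S$ disjoint from $v_i$ and $v_{i+1}$. By (Q5), $Q_{i-1}$ and $Q_i$ are joined by a path of tethered genus $h$ subsurfaces in the complement of $v_i$. So the loop is homotopic in $\mathcal Y$ to a loop in $\mathcal S$, which is null-homotopic. Now apply the retraction. ∎

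Two disjoint marked handles, their tethers, and the part of $I$ between them have a null genus 2 neighbourhood $R$. A half twist supported in $R$ exchanges the two parametrized handles and takes the first tethered handle to the second. Call this map, or its inverse, a **swap**. It preserves the compatible framing of $R$ in which the four standard curves have winding number 1.

By Lemma 8, products of swaps act transitively on the vertices of $\mathcal K(E,I)$. If the genus is at least $3h+4$, they also act transitively on edges and on 2-simplices. To see this, match the first vertices, cut them out, and repeat using the part of $I$ to the right of the tether.

### 6.2 Commutators lie in the monodromy group

Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\mathcal M$. It is a normal subgroup, and it contains all swaps by Lemma 7. Call a connected subsurface *full* if its fundamental group maps onto $G$. Write $\natural$ for boundary connected sum.

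**Lemma 9.** *Suppose that $\Sigma=\Sigma_1\natural\Sigma_2$, where $\Sigma_1$ is full and has genus at least $3h+2$. Then every $f\in\mathcal M$ is congruent modulo $\widetilde\Gamma$ to a class supported in $\Sigma_1$.*

*Proof.* Choose disjoint arcs in $\Sigma_2$, with ends on $\partial\Sigma$, that cut $\Sigma$ down to $\Sigma_1$. We make $f$ fix them one at a time. Suppose that $f$ is supported in the surface $E$ obtained by cutting along the earlier arcs. Let $\alpha$ be the next arc, with an orientation.

Choose a unit curve $c$ in a block in $\Sigma_1$. Then $E\setminus(\alpha\cup c)$ is connected and full. Choose a curve $d\subset E$ meeting each of $\alpha$ and $c$ once, oriented so that $\alpha$ crosses it from left to right. By pushing the foot of $c$ inside $E\setminus\alpha$, we can make $d$ a unit curve (Lemma 2).

The curves $c$ and $d$ span a marked handle $v$, tethered by an initial segment of $\alpha$. Its image $f(v)$ is also a marked handle. After composing $f$ with swaps in $E$, we may assume that $f$ fixes $v$. We may then assume that $f$ is the identity near $d$ and near the segment $\alpha'$ of $\alpha$ that precedes $d$.

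Let $\alpha''$ be the rest of $\alpha$. The surface obtained by cutting $E$ along $d\cup\alpha'$ is connected. In it, both $\alpha''$ and $f(\alpha'')$ join $d_+$ to the endpoint of $\alpha$. By Lemma 2(1), a push $\operatorname{Push}_d(\gamma)$ supported there takes $f(\alpha'')$ to $\alpha''$.

Since $f\in\mathcal M$, the tangent lifts of $\alpha$ and $f(\alpha)$ are homotopic rel ends in $N^\times$. By Lemma 2(2), $\gamma\in\widehat K_d$, and the push lies in $\mathcal M$. The curve $d$ is good, so the push lies in $\widetilde\Gamma$. The class $\operatorname{Push}_d(\gamma)f$ is supported in $E$ and fixes $\alpha$, as required. ∎

**Corollary 10.** *The group $\mathcal M/\widetilde\Gamma$ is abelian.*

*Proof.* Choose $n\ge3h+2$ such that $G$ has $n$ generators. By Lemma 6 we can write $\Sigma=\Sigma'\natural R$, with $R$ null of genus $n$. Then $\Sigma'$ is full, and it has genus at least $3h+2$ because $g$ is large.

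Let $a_i,b_i$ be a geometric basis of $R$. Push the foot of each $a_i$ in the complement of all the $a_j$. By Lemma 2, a suitable product $k$ of such pushes gives the based loops $k(b_i)$ any prescribed images in $G$, while $k(\Sigma')$ remains full. So we can arrange that both summands of $\Sigma=k(\Sigma')\natural k(R)$ are full.

By Lemma 9, any two elements of $\mathcal M/\widetilde\Gamma$ have representatives supported in different summands. These representatives commute. ∎

### 6.3 The abelianization

Let $MT\theta$ be the Thom spectrum of $-\theta$. Let $\Sigma^{(k)}$ be the boundary connected sum of $\Sigma$ with $k$ handles whose standard curves are unit curves. Let $\mathcal M^{(k)}$ be the corresponding stabilizer, so that $\mathcal M^{(0)}=\mathcal M$.

The components of the space of bundle maps $T\Sigma^{(k)}\to\theta$ rel boundary are contractible. So the corresponding component of the moduli space of surfaces with $\theta$-structure is a $K(\mathcal M^{(k)},1)$. The map $\pi_1\Sigma\to\pi_1Y$ is onto, and the added handles are admissible in the sense of [GRW, Definition 1.2]. The theorem of Galatius and Randal-Williams [GRW, Theorem 1.5], in dimension 2, therefore gives:

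**(Q6)** The Pontryagin–Thom construction induces an isomorphism $\operatorname{colim}_kH_1(\mathcal M^{(k)})\cong\pi_1MT\theta$.

This map sends $f$ to the bordism class $[M_f]-[M_{\mathrm{id}}]$. The same result holds for framed surfaces, with $\pi_1MT\theta$ replaced by the stable stem $\pi_3^s$.

**Lemma 11.** *If $\Sigma$ has genus at least $3h+3$, then $H_1(\mathcal M)\cong\pi_1MT\theta$. Likewise, $H_1(\operatorname{Mod}(R)[\xi])\cong\pi_3^s$ for a framed surface $R$ with connected boundary and genus at least 9.*

*Proof.* The group $\mathcal M^{(k+1)}$ acts on the simply connected complex $\mathcal K(\Sigma^{(k+1)},I)$, preserving the order of vertices. It is transitive on simplices of dimensions 0, 1 and 2. The vertex stabilizer is $\mathcal M^{(k)}$.

Consider the equivariant homology spectral sequence. Its bottom row begins
$$\mathbb Z\xleftarrow{\ 0\ }\mathbb Z\xleftarrow{\ \cong\ }\mathbb Z,$$
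so $E^2_{1,0}=E^2_{2,0}=0$. The swap of an edge commutes with the stabilizer of that edge, because their supports are disjoint. So the two face maps agree, and $d^1:E^1_{1,1}\to E^1_{0,1}$ is zero.

Hence $H_1(\mathcal M^{(k)})\to H_1(\mathcal M^{(k+1)})$ is an isomorphism for all $k\ge0$. Now apply (Q6). The framed case is identical. ∎

We have $\Omega=\pi_1(MT\theta\wedge M\mathrm{Spin})$. The unit map $\mathbb S\to M\mathrm{Spin}$ is an isomorphism on $\pi_i$ for $i\le2$, and $\pi_3M\mathrm{Spin}=0$. So its cofibre $Q$ is 3-connected, and $\pi_4Q\to\pi_3^s$ is onto.

The spectrum $MT\theta$ has its bottom cell in dimension $-2$. Thus $\pi_1(MT\theta\wedge Q)=0$, and the bottom cell induces an isomorphism $\pi_4Q\cong\pi_2(MT\theta\wedge Q)$. We obtain an exact sequence
$$\pi_3^s\longrightarrow\pi_1MT\theta\longrightarrow\Omega\longrightarrow0 .\tag{7}$$

*Proof of Theorem B(2).* The map $\beta$ is the composite
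$$\mathcal M\to H_1(\mathcal M)\cong\pi_1MT\theta\to\Omega.$$
So it is a surjective homomorphism.

Let $R\subset\Sigma$ be a null subsurface with connected boundary and compatible framing $\xi$. The bundle map $TR\to\theta$ is homotopic to the one given by $\xi$ and a fibre of $\theta$. By naturality of the Pontryagin–Thom construction, $\operatorname{Mod}(R)[\xi]\to\pi_1MT\theta$ factors through $\pi_3^s$.

Every vanishing cycle lies in a block in $\Sigma$, and it has winding number 0 for some compatible framing of that block. By (7), its twist lies in $\ker\beta$. Hence $\Gamma$ is contained in the image of $\ker\beta$.

Conversely, take $R$ of genus 9, using Lemma 6. By Lemma 11 and (7),
$$\ker\beta=[\mathcal M,\mathcal M]\cdot\operatorname{Mod}(R)[\xi].$$
Both factors map into $\Gamma$, by Corollary 10 and Lemma 7. ∎

## 7. Proof of Theorem C, and examples

*Suppose that $G$ is infinite.* The curve $a$ has a null dual, so $\pi_1(C\setminus a)\to G$ is onto. By Lemma 2, the homomorphisms $\rho\circ\operatorname{Push}_a(\gamma)_*$ all agree on $\pi_1(C\setminus a)$. On a loop crossing $a$ once, they take every value in $G$.

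If two of them are conjugate, the conjugating element centralizes $G$, so they are equal. Thus the conjugacy class of $\rho$ has an infinite $\operatorname{Mod}(C)$-orbit. Since $\Gamma$ fixes this class, $\Gamma$ has infinite index.

*Suppose that $G$ is finite and $g\ge g_0$.* Then $\pi_2X\otimes\mathbb Q\to H_2(X;\mathbb Q)$ is onto. Since $N\cdot C=2-2g\ne0$, we have $r>0$. So $\widehat G$ is finite, and $\operatorname{Mod}(C)[\varphi]$ has finite index. In particular it is finitely generated.

The classifying map $Y\to\mathbb{CP}^\infty$ of $\theta$ has rationally acyclic fibre $K(\widehat G,1)$. Hence $\Omega\otimes\mathbb Q=H_3(Y;\mathbb Q)=0$. By Theorem B, $\operatorname{Mod}(C)[\varphi]/\Gamma$ is a finitely generated torsion abelian group, so it is finite. ∎

**Simply connected surfaces.** If $G=1$, then $\mathcal X$ is connected by (Q5), with no further condition on $g$. So every admissible curve is a vanishing cycle. With the generation theorem of [CS1], this recovers the main theorem of [BS2] for every 6-jet ample $L$, without assuming that $L$ decomposes as a product.

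**The bordism invariant is needed.** Suppose that $r=1$ in Theorem B. Then $\operatorname{Mod}(C)[\varphi]$ is the stabilizer of the conjugacy class of $\rho$. Every vanishing cycle lies in a null genus 3 subsurface. The mapping class group of that subsurface is perfect and maps into this stabilizer. So $\Gamma$ is exactly the commutator subgroup of the stabilizer.

This applies when $X$ is an Enriques surface and $L$ is numerically primitive. The stabilizer is then that of an unramified double cover of $C$, and its abelianization is nontrivial by Sato [Sa]. So, in contrast with the simply connected case, $\Gamma$ can be a proper subgroup of $\operatorname{Mod}(C)[\varphi]$.
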